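\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
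\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Reflection quotients of abelian varieties in good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof, with no classification and no machine computation,
that the quotient of an abelian variety by an irreducible crystallographic
reflection group is a weighted projective space, provided that the
characteristic does not divide the order of the linear part of the group.
In particular we obtain a uniform proof of both conjectures of Bernstein and
Schwarzman, which Rains established case by case. Rains's theorem also covers
(with five exceptions) the characteristics that do divide the order; that
part of his theorem is not reproved here.
\end{abstract}

\tableofcontents

\section{Introduction}

The invariants of a finite complex reflection group form a polynomial ring,
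and this fact has two quite different proofs. Shephard and Todd \cite{ST}
listed the groups and examined each one. Chevalley \cite{Ch} observed instead
that for a reflection $r$, the difference $f-rf$ is divisible by the equation
of the mirror, so that a counterexample of least degree would have to be
invariant. The second method works whenever the order of the group is
invertible in the field.

The analogous question for a reflection group $G$ acting on an abelian
variety $A$ is whether $A/G$ is a weighted projective space. For Weyl groups
it was answered in \cite{Lo,KP,BS}, and there is a uniform proof by way of
principal bundles on elliptic curves \cite{FM}. Bernstein and Schwarzman
\cite{BS} conjectured a positive answer for all irreducible complex
crystallographic reflection groups, and also predicted which line bundles
have polynomial rings of invariants. After results in rank $2$ (e.g.,
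\cite{TY}) and for Klein's group in rank $3$ \cite{MM}, both conjectures were
proved by Rains \cite{Ra}, who extended them to every characteristic, apart
from five quaternionic counterexamples. His proof, the only general one we
know of, is of the Shephard--Todd kind. It classifies the actions, identifies
some quotients with moduli spaces of del Pezzo surfaces, and settles the
largest complex cases by computer. He poses the problem of finding a proof
free of classification.

Our main result (Theorem \ref{thm:main} below) is a proof of Chevalley's
kind, valid in the same range as Chevalley's: characteristic $0$, and
characteristic $p$ not dividing the order of the linear part of $G$.
\emph{This is less than the full statement of \cite[Theorem 2.5]{Ra}.} We
prove nothing when $p$ divides that order, and those cases include all of the
quaternionic groups. We also do not compute the weights. Within its range the
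proof is self-contained and uses no result of \cite{Ra}.

The obstacle to copying Chevalley's argument is that the class of a mirror is
not proportional to the polarization, so that dividing by it takes us out of
the graded ring. We make room by allowing all line bundles on \'etale covers
of $A$, so that a degree becomes a rational N\'eron--Severi class. We truncate
the minimal resolution of the residue field of the invariant ring, view it as
a complex on $A$, and follow its homology as the degree increases. Up to a
cover, the quotient by one reflection is the product of $\P^1$ and an abelian
variety, and the splitting of vector bundles on $\P^1$ has two consequences.
First, the ranks of the homology satisfy a Gr\"onwall inequality, so that new
homology can only appear at a discrete set of degrees. Second, at such a
degree it appears at only finitely many line bundles, and then Chevalley's
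argument shows that it is invariant. But invariant homology is homology of the
resolution, and so vanishes. From this we read off that the resolution is
finite.

Several ingredients are borrowed. The rank functions are those of Barja,
Pardini and Stoppino \cite{BPS} and Jiang and Pareschi \cite{JP}, and
inequality \eqref{eq:codim} is akin to the convexity proved in \cite{BPS}.
Lemma \ref{lem:open} is a variant of Hacon's criterion \cite{Ha,JP} and rests
on a calculation of Mukai \cite{Mk}. Lemma \ref{lem:basic}(c) is a case of
Steinberg's theorem on exterior powers of reflection representations, and the
lifting of reflections in Proposition \ref{prop:exists} follows
\cite[\S2.1]{Ra}. We include proofs of all of these. The new part is Sections
4 and 5.

It remains open to treat bad characteristic uniformly. We use the hypothesis
on $p$ to split direct images under covers, to descend line bundles, and,
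most seriously, to commute invariants with homology in Section 5. Rains's
counterexamples show that it cannot simply be dropped.

Section 2 states the theorems and reduces them to a statement about a single
line bundle. Section 3 introduces rank functions and proves two vanishing
lemmas that do not involve the group. Section 4 contains the calculation on
$\P^1$ and its two consequences, and Section 5 applies them to the resolution.

\medskip
{\bf Notation}. We work over an algebraically closed field $k$. An integer is
\emph{admissible} if it is nonzero in $k$, and $\Q_k\subset\Q$ is the ring of
fractions with admissible denominator. Throughout, $A$ is an abelian variety
of dimension $n\ge1$ and $\hat A=\Pic^0(A)$. For a bounded complex of sheaves,
$H^i$ means hypercohomology. We use the following facts from \cite{Mu}: an
ample bundle $\cN$ has cohomology only in degree $0$, of dimension
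$(\cN^n)/n!$; a nontrivial $P\in\hat A$ has no cohomology; and $H^*(A,\sO)$ is
the exterior algebra on $H^1(A,\sO)=\Lie\hat A$.

\section{Reflection groups and line bundles}

\subsection{Statement of the theorems}

Any automorphism $g$ of the variety $A$ has the form $z\mapsto g_0z+t$, where
the linear part $g_0=\Lin(g)$ fixes $0$. A \emph{reflection} is an
automorphism $r\ne1$ of finite order that fixes a hypersurface pointwise. Its
\emph{root curve} is the elliptic curve $E_r=\im(1-r_0)$. The components of
its fixed locus, which we call its \emph{mirrors}, are cosets of the reduced
identity component $B_r$ of $\ker(1-r_0)$. The reflections with linear part
$r_0$ are the maps $z\mapsto r_0z+t$ with $t\in E_r$.

We take the following definitions from \cite{Ra}. Let $G\subset\Aut(A)$ be a
finite group scheme generated by its subscheme of reflections, and consider
the root curves of the reflections in $\Lin(G)$. The group is
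\emph{irreducible} if some orbit of root curves generates $A$. Let $A^+$ be
the quotient of the product of all the root curves by the reduced identity
component of the kernel of the sum map to $A$, so that $A^+\to A$ is a
$\Lin(G)$-equivariant isogeny. The group is \emph{crystallographic} if the
group scheme $G^+$ of lifts of $G$ to $A^+$ is again generated by reflections.

\begin{thm}\label{thm:main}
Let $G\subset\Aut(A)$ be an irreducible crystallographic reflection group
such that $|\Lin(G)|$ is admissible. Then $A/G$ is a weighted projective
space.
\end{thm}

The same proof gives the second conjecture of \cite{BS}.

\begin{thm}\label{thm:second}
Let $k=\C$, let $\cL$ be ample, and let $G\subset\Aut(A,\cL)$ be a finite
group whose image in $\Aut(A)$ is an irreducible reflection group. Let $T$ be
the complement of the zero section in $\cL$. Suppose that the group
$\tilde G$ of all lifts of elements of $G$ to the universal cover $\tilde T$
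is generated by elements that fix a hypersurface pointwise. Then
$\bigoplus_{d\ge0}H^0(A,\cL^d)^G$ is a polynomial ring.
\end{thm}

In Theorem \ref{thm:main} we may divide $A$ and $G$ by $G\cap A$, retaining
the original $A^+$ and $G^+$. In Theorem \ref{thm:second} we may divide $T$
and $G$ by the subgroup with trivial linear part; this subgroup acts freely on
$T$, so we keep the same $\tilde G$ and only rescale the grading. \emph{From
now on, then, $G\subset\Aut(A)$ is an irreducible reflection group of
admissible order containing no nontrivial translation.}

\subsection{Consequences of irreducibility}

Let $r\in G$ be a reflection of order $e$ with mirror $D$, and put $E=E_r$,
$B=B_r$ and $\zeta=r_0|_E$. Then $\zeta$ has order $e$. If $\zeta^j\ne1$, the
sum of the powers of $\zeta^j$ is zero, and so the fixed subscheme of
$\zeta^j$ lies in $E[e]$. In particular $E\cap B\subset E[e]$. Thus addition
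$E\times B\to A$ is an isogeny of admissible degree $D\cdot E$, and it
intertwines $(\zeta,1)$ with $r_0$. Since $1-\zeta$ is an isogeny, a
$(\zeta,1)$-invariant class in $\NS(E\times B)$ has no component in
$\Hom(B,\hat E)$. Every line bundle in such a class is therefore an external
product.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(a)] Neither $A$ nor $\hat A$ has a nonzero proper $\Lin(G)$-stable
abelian subvariety, and $\hat A^G$ is killed by $|G|$.
\item[(b)] $\NS(A)^G\cong\Z$.
\item[(c)] $H^j(A,\sO)^G=0$ for $j>0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Fix an invariant polarization. Let $A_1\subset A$ be stable, with
complement $A_2$. Since $E_r=(1-r_0)A_1+(1-r_0)A_2$, each root curve, and
hence its whole orbit, lies in $A_1$ or in $A_2$. So one of the two is $A$.
The polarization transfers the statement to $\hat A$. The image of
$\sum_gg^*$ is an abelian subvariety of $\hat A$ fixed pointwise by $G$, so
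$\sum_gg^*=0$, and the last claim follows.

(b) If $\xi$ is invariant and $\xi\cdot E=0$, then the pullback of $\xi$ to
$E\times B$ comes from $B$. So the associated map $A\to\hat A$ kills $E$, and
is zero by (a). Thus $\xi\mapsto\xi\cdot E$ embeds $\NS(A)^G$ in $\Z$.

(c) Let $V=H^1(A,\sO)$. Since $\sum_gg^*=0$, we have $V^G=0$. The isogeny
$E\times B\to A$ shows that a reflection $r$ acts on $V$ diagonalizably, with
fixed space a hyperplane $\ker\alpha_r$. The forms $\alpha_r$ span $V^*$
because $V^G=0$. An invariant in $\wedge^jV$ lies in $\wedge^j\ker\alpha_r$
for every $r$, so it is killed by contraction with every $\alpha_r$, and is
zero.
\end{proof}

\subsection{Fundamental line bundles}

For admissible $m>0$, write $[m]:A_m\to A$ for multiplication by $m$, and
$W_m\subset\Aut(A_m)$ for the group of lifts of elements of $G$. It is an
extension of $G$ by $A[m]$, and $W_m$-linearized bundles on $A_m$ are the same
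as $G$-linearized bundles on $A$. Let $r$ be a reflection in $G$ or $W_m$ and
$D$ one of its mirrors. On a linearized line bundle $\cM$, the reflection acts
along $D$ by a constant. We call the pair $(r,D)$ \emph{strong for $\cM$} if
this constant is $1$.

Call an ample $G$-linearized line bundle $\cL$ \emph{fundamental} if
\begin{itemize}
\item[(F1)] every $W_m$ is generated by the reflections that occur in strong
pairs for $[m]^*\cL$, and
\item[(F2)] if every strong pair for $\cL$ is strong for a $G$-linearized line
bundle $\cM$, then $\cM$ is equivariantly isomorphic to $\cL^j$ for some
$j\in\Z$.
\end{itemize}

\begin{thm}\label{thm:poly}
If $\cL$ is fundamental, then $S=\bigoplus_{d\ge0}H^0(A,\cL^d)^G$ is a
polynomial ring on homogeneous generators.
\end{thm}

Since $\Proj S=A/G$, the next two propositions reduce Theorems \ref{thm:main}
and \ref{thm:second} to this one. Note first that for any mirror $D$, the
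divisor $\sum_{g\in G}gD$ has an invariant local equation near each orbit.
So every pair is strong for $\sO(\sum_ggD)$.

\begin{prop}\label{prop:exists}
If $G$ is crystallographic, then there is a fundamental line bundle.
\end{prop}

\begin{proof}
We first show that $W_m$ is generated by reflections. By hypothesis the finite
group $G^+(k)$ is generated by reflections. Every root curve of $\Lin(G)$
belongs to one of them. To see this, let $\Delta$ be the sum of one orbit of
the divisors $B_r$, and let $\chi$ be the character of $\Lin(G)$ on the fiber
of $\sO(\Delta)$ at $0$. For a reflection $r_0$ we may compute $\chi(r_0)$ at
a general point of $B_r$, and find that $\chi(r_0)\ne1$ exactly when
$B_r\subset\Delta$. So any generating set of reflections meets every orbit of
the $B_r$, and $B_r$ determines $E_r$ as its complement under the
polarization.

Let $W_m^+$ be the group of lifts of $G^+(k)$ along $[m]:A^+\to A^+$. A
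reflection $z\mapsto r_0z+t$ of $G^+(k)$, with root curve $E^+\subset A^+$,
lifts to the reflections $z\mapsto r_0z+t'$ with $t'\in E^+$ and $mt'=t$. So
the reflection subgroup of $W_m^+$ surjects on $G^+(k)$ and contains each
$E^+[m]$. These generate $A^+[m]$, because the kernel of $\prod E_r\to A^+$ is
an abelian variety, hence divisible. Thus $W^+_m$ is generated by reflections,
and so is its quotient $W_m$.

Now consider the group of $G$-linearized line bundles for which every pair is
strong. If such a bundle $P$ lies in $\hat A$, take $m=|G|$. Then
$[m]^*P\cong P^m$ is trivial by Lemma \ref{lem:basic}(a), and $W_m$ acts on it
by a character which is trivial on reflections. So $P$ is equivariantly
trivial. The group therefore embeds in $\NS(A)^G\cong\Z$, and it contains
$\sO(\sum_ggD)$, so is nonzero. Its ample generator satisfies (F1) and (F2).
\end{proof}

\begin{prop}
Under the hypotheses of Theorem \ref{thm:second}, $\cL$ is fundamental.
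\end{prop}

\begin{proof}
The group $\tilde G$ acts on $T\times_AA_m$ through its quotient $W_m$. A
nontrivial element fixing a hypersurface is not a deck transformation, so maps
to a nontrivial element of $W_m$ fixing a hypersurface in $T\times_AA_m$. That
hypersurface is $\C^*$-stable, and so lies over the mirror of a strong pair.
This gives (F1).

Let $\cM$ be as in (F2). By Lemma \ref{lem:basic}(a,b), $\cM^a\cong\cL^b$
equivariantly for some $a>0$ and $b$. So the pullback of $\cM^a$ to $T$ has an
invariant homogeneous trivialization. Its $a$-th roots form an equivariant
$\mu_a$-torsor on $T$, that is, a character of $\tilde G$. The assumption on
$\cM$ makes this character trivial on the given generators. So the pullback of
$\cM$ has an invariant trivialization, which is homogeneous since its $a$-th
power is. This is an equivariant isomorphism of $\cM$ with a power of $\cL$.
\end{proof}

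\section{Rank functions}

\subsection{Fractional twists}

A \emph{cover} $\nu:A'\to A$ is an isogeny of admissible degree followed by a
translation. Every cover is dominated by some $A_m$. Let $\cK$ be a bounded
complex of coherent sheaves on $A$. For a line bundle $\cM$ on a cover, put
$H^i(\cK;\cM)=H^i(A',\nu^*\cK\otimes\cM)$. If $\mu:A''\to A'$ is a further
cover, then $\mu_*\sO$ is the sum of the line bundles in $\ker\mu^*$, and so
\begin{equation}\label{eq:split}
H^i(\cK;\mu^*\cM)=\bigoplus_{P\in\ker\mu^*}H^i(\cK;\cM\otimes P).
\end{equation}
We say that $\cM$ \emph{has class} $\xi\in\NS(A)\otimes\Q_k$ if its class on
$A'$ is $\nu^*\xi$. Since $[m]^*$ multiplies classes by $m^2$, every $\xi$ is
realized on some cover. Define
\[
h^i_\cK(\xi)=\frac{\dim H^i(\cK;\cM)}{\deg\nu}
\qquad\text{for general $\cM$ of class $\xi$.}
\]
By semicontinuity the general value is the least one, and by \eqref{eq:split}
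it does not depend on the cover.

\subsection{Two vanishing lemmas}

In this subsection $\cK$ is a bounded complex of vector bundles on $A$, and
$q$ is an integer such that
\begin{equation}\label{eq:low}
H^i(A,\cK\otimes P)=0\qquad\text{for all $i<q$ and all $P\in\hat A$.}
\end{equation}
Recall that a perfect complex on a projective variety whose derived fibers
have no cohomology in degrees $<q$ is represented by a bounded complex of
vector bundles in degrees $\ge q$.

\begin{lem}\label{lem:open}
Let $\cN$ be ample, of class $\lambda$. Then $h^i_\cK(-\lambda/s)=0$ for all
$i<q$ and all admissible $s$, of either sign, with $|s|$ sufficiently large.
\end{lem}

\begin{proof}
Let $\sigma:A\times A\to A$ be addition, and put
\[
\Lambda=\sigma^*\cN\otimes p_1^*\cN^{-1}\otimes p_2^*\cN^{-1},\qquad
\cG_P=Rp_{2*}\bigl(p_1^*(\cK\otimes P)\otimes\Lambda\bigr).
\]
As $P$ varies, the $\cG_P$ form a perfect complex on $A\times\hat A$, which by
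\eqref{eq:low} is represented by vector bundles in degrees $\ge q$. Put
$\iota=0$ if $s>0$ and $\iota=n$ if $s<0$. Serre vanishing (relative to
$\hat A$) and duality show that for large $|s|$ and all $P$,
\[
H^i(A,\cG_P\otimes\cN^s)=0\qquad(i<q+\iota).
\]
This group equals $H^i(A,\cK\otimes P\otimes\cE)$, where
$\cE=Rp_{1*}(\Lambda\otimes p_2^*\cN^s)$. By \eqref{eq:split}, the complex
$[s]^*(\cK\otimes\cE)$ has no cohomology in degrees $<q+\iota$. Since
$([s]\times1)^*\Lambda\cong\Lambda^s$, base change gives
\[
[s]^*\cE\cong Rp_{1*}(\sigma^*\cN^s\otimes p_1^*\cN^{-s})
\cong H^\iota(A,\cN^s)\otimes\cN^{-s}[-\iota].
\]
So $H^i(A,[s]^*\cK\otimes\cN^{-s})=0$ for $i<q$. On the cover $[s]$, the
bundle $\cN^{-s}$ has class $-\lambda/s$.
\end{proof}

\begin{lem}\label{lem:mirror}
Suppose also that $H^q(A,\cK\otimes P)=0$ for all but finitely many
$P\in\hat A$. If $D$ is a coset of an abelian subvariety $B$ of codimension
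$1$, then $H^q(A,\cK(-D))=0$.
\end{lem}

\begin{proof}
Let $\Sigma\subset A\times(A/B)$ be the graph of the quotient map, and $D_v$
the fiber over $v\in A/B$. The divisor $\Sigma$ has degree $1$ on the elliptic
curves $\{z\}\times A/B$, so $Rp_{1*}\sO(\Sigma)=\sO$. Hence the complex
\[
\cG=Rp_{2*}\bigl(p_1^*\cK(-D)\otimes\sO(\Sigma)\bigr)
\]
on $A/B$ has the same hypercohomology as $\cK(-D)$. Its derived fiber at $v$
is $R\Gamma(A,\cK(D_v-D))$, and $v\mapsto\sO(D_v-D)$ is a nonconstant map to
$\hat A$. So $\cG$ is represented by vector bundles in degrees $\ge q$. Its
$q$-th cohomology sheaf is then a subsheaf of a vector bundle, and is
generically zero, so is zero. Therefore $H^q(A/B,\cG)=0$.
\end{proof}

\section{Complexes defined over the invariant ring}

Fix a fundamental bundle $\cL$, with class $\ell$ and invariant ring $S$. From
now on ``strong'' means strong for $\cL$ or its pullbacks. An
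\emph{$S$-complex} is a bounded complex $\cC$ whose terms are finite direct
sums of powers of $\cL$ and whose differentials are matrices with entries in
$S$. Such a complex is $G$-linearized.

\subsection{A single reflection}

Let $(r,D)$ be a strong pair in $G$, with $e$, $E$, $B$, $\zeta$ as in
Subsection 2.2.

\begin{lem}\label{lem:numbers}
We have $\sum_{g\in G}[gD]=c\ell$, where $c$ and $\ell\cdot E$ are admissible
positive integers.
\end{lem}

\begin{proof}
By (F2), $\sO(\sum_ggD)\cong\cL^c$ for an integer $c$. Intersecting with
$\ell^{n-1}$ gives $|G|(D\cdot\ell^{n-1})=c\,\ell^n$. On $E\times B$, the
class $\ell$ is an external sum and $[D]$ comes from $E$, so that
$(D\cdot\ell^{n-1})/\ell^n=(D\cdot E)/(n\,\ell\cdot E)$. Thus
$nc\,(\ell\cdot E)=|G|(D\cdot E)$, which is positive and admissible.
\end{proof}

Choose $o\in D$ and consider the cover
\[
\nu:E\times B\to A,\qquad(u,b)\mapsto o+|G|(u+b),
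\]
which intertwines $(\zeta,1)$ with $r$. If a nontrivial power of $\zeta$ fixes
$u$, then $eu=0$, so $\nu(u,b)\in D$. Hence all stabilizers in
$\langle r\rangle$ act trivially on the fibers of $\nu^*\cL$. Since $e$ is
admissible, averaging produces invariant local generators. So $\nu^*\cL$
descends to $(E/\langle\zeta\rangle)\times B=\P^1\times B$, as do the
invariant sections of its powers, and so does $\nu^*\cC$ for any $S$-complex
$\cC$.

For admissible $m>0$, we call $\nu\circ[m]$ the \emph{product cover of level
$m$}. The pullback of $\cC$ to it has the form $(\psi\times1)^*\cC'$. Here
$\cC'$ is a complex of vector bundles on $\P^1\times B$, and $\psi$ is the
composition of $[m]$ with $E\to\P^1$, of degree $\kappa=em^2$. Call a line
bundle on $E$ \emph{special} if it is of the form $\psi^*\sO(j)$. There is at
most one special bundle of each degree, and it is $\zeta$-invariant.

\begin{lem}\label{lem:rankone}
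Let $\cM$ be a nonspecial line bundle of degree $a$ on $E$, where
$j\kappa\le a\le(j+1)\kappa$, and let $\cN$ be a line bundle on $B$. Then
\[
\dim H^i(\cC;\cM\boxtimes\cN)
=(a-j\kappa)\beta_j+((j+1)\kappa-a)\beta_{j-1},
\]
where $\beta_j=\dim H^i(\P^1\times B,\cC'\otimes(\sO(j)\boxtimes\cN))$. In
particular, this dimension is the same for all nonspecial $\cM$ of degree $a$.
\end{lem}

\begin{proof}
The bundle $\psi_*\cM$ is a sum of $\kappa$ line bundles. Since $\cM$ is not
special, $\cM\otimes\psi^*\sO(-j-1)$ has no $H^0$, while
$\cM\otimes\psi^*\sO(-j)$ has no $H^1$ and has $h^0=a-j\kappa$. So
\[
\psi_*\cM\cong\sO(j)^{a-j\kappa}\oplus\sO(j-1)^{(j+1)\kappa-a},
\]
and the projection formula gives the result.
\end{proof}

\begin{cor}\label{cor:affine}
For $x\in\Q_k$, the function $t\mapsto h^i_\cC(x\ell-t[D])$ of $t\in\Q_k$ is
affine on any interval on which $|G|^2(x\ell-t[D])\cdot E$ stays weakly
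between two consecutive integers.
\end{cor}

\begin{proof}
Given three values of $t$, take $m$ such that all three classes are realized
on the product cover of level $m$. They are realized by external products, the
class on $B$ does not depend on $t$, and the degree on $E$ is
$a=m^2|G|^2(x\ell-t[D])\cdot E$. So Lemma \ref{lem:rankone} applies to all
three with the same $j$ and the same general $\cN$.
\end{proof}

\subsection{Jump loci}

The following is our version of Chevalley's argument.

\begin{prop}\label{prop:jump}
Let $\cC$ be an $S$-complex and $x\in\Q_k$, and suppose that
$h^i_\cC(x\ell)=0$ for all $i<0$. If $x\in\Z$, suppose also that
$H^i(A,\cC\otimes\cL^x)^G=0$ for all $i<0$. Then $H^i(\cC;\cM)=0$ for all
$i<0$ and \emph{every} line bundle $\cM$ of class $x\ell$ on every cover.
\end{prop}

\begin{proof}
Suppose not, and let $q<0$ be the least degree in which some $H^q(\cC;\cM)$ is
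nonzero. On each cover realizing $x\ell$, consider the locus of bundles $\cM$
of that class with $H^q(\cC;\cM)\ne0$. It is closed, and by hypothesis it is a
proper subset of the corresponding torsor under $\Pic^0$. By \eqref{eq:split},
the locus on a further cover is the image of this one under the finite map
given by pullback. So we may fix $m$ such that the locus $V_m$ on $A_m$ is
nonempty.

\emph{Step 1: $V_m$ is finite.} Let $Y$ be a component of $V_m$ of largest
dimension, and let $(r,D)$ be a strong pair in $G$. Its product cover of level
$m$ factors through
\[
\nu_m:E\times B\to A_m,\qquad(u,b)\mapsto o_m+|G|(u+b),\qquad mo_m=o.
\]
Then $Y'=\nu_m^*Y$ is a component of the locus on $E\times B$, and consists of
external products. The isogeny $\nu_m^*:\hat A\to\hat E\times\hat B$
intertwines $r^*$ with $(\zeta^*,1)$. There are two cases.
\begin{itemize}
\item[(i)] Every member of $Y'$ has special first factor. Then
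$\nu_m^*(Y-Y)\subset0\times\hat B$. So $(1-r^*)(Y-Y)$ is finite and connected,
hence zero, and $r^*$ fixes $Y-Y$ pointwise.
\item[(ii)] The general member of $Y'$ has nonspecial first factor. By Lemma
\ref{lem:rankone} and closure, the irreducible set $Y'+\hat E$ lies in the
locus, so equals $Y'$. Then $Y+\im(1-r^*)$ is irreducible and maps finitely to
$Y'$, so equals $Y$.
\end{itemize}
Let $U\subset\hat A$ be the sum of the curves $\im(1-r^*)$ over the pairs of
type (ii). It is stable under the reflections of type (ii). It lies in $Y-Y$,
so is fixed by those of type (i). By (F1) it is $G$-stable, and $U\ne\hat A$
because $Y+U=Y$ is a proper subset. So $U=0$ by Lemma \ref{lem:basic}(a). Thus
every pair has type (i), $Y-Y$ lies in the finite group $\hat A^G$, and $Y$ is
a point. Write $Y=\{\cM\}$.

\emph{Step 2: we may assume that $w^*\cM\cong\cM$ for all $w\in W_m$.} The
elements $w$ for which $w^*\cM\otimes\cM^{-1}\in\hat A$ has finite admissible
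order form a subgroup of $W_m$. It contains $A[m]$, by the theorem of the
square. For a strong pair $(r,D)$, the map $\nu_m$ intertwines $(\zeta,1)$
with a lift $\tilde r\in W_m$ of $r$. By (i), $\nu_m^*\cM$ is
$(\zeta,1)$-invariant, so $\tilde r^*\cM\otimes\cM^{-1}\in\ker\nu_m^*$ and
$\tilde r$ is in the subgroup. By (F1) the subgroup is all of $W_m$. Choose an
admissible $m'$ killing all of these torsion bundles, and replace $m$ by $mm'$
and $\cM$ by $[m']^*\cM$. The locus $V_m$ is still finite and contains $\cM$.

\emph{Step 3: the cohomology is invariant.} Put $\cK=[m]^*\cC\otimes\cM$. For
each strong pair $(r,D)$ in $W_m$, let $\hat r$ be the lift of $r$ to $\cM$
that is the identity along $D$. Then $\hat r$ acts on $\cK$, and is the
identity on $\cK|_D$. Compute cohomology using a covering by $r$-stable affine
open sets. The operator $1-\hat r$ maps the \v Cech complex of $\cK$ into that
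of $\cK(-D)$. By the choice of $q$ and Step 1, Lemma \ref{lem:mirror} applies
and gives $H^q(A_m,\cK(-D))=0$. So $\hat r$ acts trivially on $H^q(A_m,\cK)$.

Let $\hat W$ be the group generated by the $\hat r$. It surjects on $W_m$ by
(F1), and the kernel consists of scalars. Since $\hat W$ acts trivially on the
nonzero space $H^q(A_m,\cK)$, the kernel is trivial. So $\cM$ is
$W_m$-linearized, and every strong pair is strong for $\cM$. Descending to $A$
and applying (F2), we get $\cM\cong[m]^*\cL^j$ equivariantly. Therefore
$x=j\in\Z$, and
\[
H^q(A,\cC\otimes\cL^x)^G=H^q(A_m,\cK)^{W_m}=H^q(A_m,\cK)\ne0,
\]
a contradiction.
\end{proof}

\subsection{A growth estimate}

Rank functions of general complexes can change behavior at irrational points
\cite{JP}, where Proposition \ref{prop:jump} says nothing. The next estimate
prevents homology from appearing at such points. Fix one strong pair $(r,D)$
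in $G$, with root curve $E$, and put $N=|G|^2(\ell\cdot E)$. By Lemma
\ref{lem:numbers}, $N$ is admissible.

\begin{prop}\label{prop:growth}
Let $\cC$ be an $S$-complex involving only nonnegative powers of $\cL$. Let
$u\ge0$ be an integer, and let $x,y\in\Q_k$ satisfy $u/N<y<x\le(u+1)/N$. Put
$\delta=y-u/N$. Then for every $i$,
\[
h^i_\cC(y\ell)\ge\exp\bigl(-|G|(x-y)/\delta\bigr)\,h^i_\cC(x\ell).
\]
\end{prop}

\begin{proof}
Write $f=h^i_\cC$ and $\eta_g=[gD]/c$, so that $\ell=\sum_{g\in G}\eta_g$ and
each $\eta_g$ is nef. Take $z,\epsilon\in\Q_k$ with $0<\epsilon\le\delta$ and
$y\le z-\epsilon<z\le x$, and put $\xi=z\ell$.

We have $0\le\eta_g\cdot gE\le\ell\cdot E$. So for $0\le t\le\delta$, the
number $|G|^2(\xi-t\eta_g)\cdot gE$ lies in $[u,u+1]$. By Corollary
\ref{cor:affine}, applied to the strong pair $(grg^{-1},gD)$, the function
$f(\xi-t\eta_g)$ is affine on this interval. It is nonnegative at $t=\delta$,
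and so
\begin{equation}\label{eq:onedir}
f(\xi)-f(\xi-\epsilon\eta_g)\le\frac\epsilon\delta f(\xi).
\end{equation}

To combine the directions, let $\cZ^j$ be the kernel of $\cC^j\to\cC^{j+1}$,
and put $z_j=h^0_{\cZ^j}$. We claim that
\begin{equation}\label{eq:codim}
z_j(\xi)-z_j(\xi-\epsilon\ell)\le
\sum_g\bigl(z_j(\xi)-z_j(\xi-\epsilon\eta_g)\bigr).
\end{equation}
Pass to a cover on which $\xi$ is realized and each $\epsilon\eta_g$ is the
class of an effective divisor $\Delta_g$. After translating these divisors, we
may assume that no two have a common component. Let $\cM$ be general of class
$\xi$; then the bundles $\cM(-\Delta_g)$ and $\cM(-\sum\Delta_g)$ are general
as well. A section of a vector bundle that vanishes on each $\Delta_g$
vanishes on their sum. Hence, inside $H^0(\cZ^j;\cM)\subset H^0(\cC^j;\cM)$,
\[
H^0\bigl(\cZ^j;\cM(-\textstyle\sum\Delta_g)\bigr)
=\bigcap_gH^0\bigl(\cZ^j;\cM(-\Delta_g)\bigr).
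\]
The codimension of an intersection of subspaces is at most the sum of their
codimensions, and this is \eqref{eq:codim}.

The classes $\xi$, $\xi-\epsilon\eta_g$ and $\xi-\epsilon\ell$ are ample. At
an ample class the terms of $\cC$ have no higher cohomology, and so
\[
f=z_i+z_{i-1}-\chi,
\]
where $\chi=h^0_{\cC^{i-1}}$ is a polynomial in the class, by Riemann--Roch.
By Taylor's formula, $\chi$ satisfies \eqref{eq:codim} with equality up to an
error of at most $K\epsilon^2$, with $K$ independent of $z$ and $\epsilon$.
Together with \eqref{eq:onedir}, this gives
\[
f((z-\epsilon)\ell)\ge\Bigl(1-\frac{|G|\epsilon}\delta\Bigr)f(z\ell)
-K\epsilon^2.
\]
Take $\epsilon=(x-y)/s$ with $s$ large and admissible, and iterate $s$ times:
\[
f(y\ell)\ge\Bigl(1-\frac{|G|(x-y)}{s\delta}\Bigr)^sf(x\ell)
-\frac{K(x-y)^2}s.
\]
Now let $s\to\infty$.
\end{proof}

Say that $\cC$ is \emph{exact at} $x\in\Q_k$ if $h^i_\cC(x\ell)=0$ for all
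$i<0$.

\begin{cor}\label{cor:step}
Let $\cC$ be an $S$-complex involving only nonnegative powers of $\cL$.
Suppose that $\cC$ is exact at $0$ and that $H^i(A,\cC)^G=0$ for $i<0$. Then
$\cC$ is exact at every $x\in[0,1]\cap\Q_k$, and at $-1/s$ for all large
admissible $s$.
\end{cor}

\begin{proof}
Suppose that $\cC$ is exact at $u/N$, where $0\le u<N$. This number is an
integer only for $u=0$, so Proposition \ref{prop:jump} applies. Choose $\cM$
of class $(u/N)\ell$ on some $A_m$. We may then apply Lemma \ref{lem:open} on
$A_m$, with $q=0$, $\cK=[m]^*\cC\otimes\cM$ and $\cN=[m]^*\cL$. It shows that
$\cC$ is exact at $u/N\pm1/s$ for all large admissible $s$. Taking
$y=u/N+1/s$ in Proposition \ref{prop:growth}, we find that $\cC$ is exact at
every $x\in\Q_k$ with $u/N<x\le(u+1)/N$. The claim follows by induction on
$u$.
\end{proof}

\section{Resolving the residue field}

We use the graded form of Serre's criterion: if $S$ is a finitely generated
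nonnegatively graded commutative $k$-algebra with $S_0=k$, and $k$ has a
finite graded free resolution over $S$, then $S$ is a polynomial ring on
homogeneous generators \cite[\S6.2]{Be}.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
The ring $S$ is finitely generated, since $\cL$ is ample and $G$ is finite.
Let $F\to k$ be the minimal graded free resolution, with
$F_i=\bigoplus_jS(-j)^{b_{ij}}$. By minimality, $b_{ij}=0$ for $j<i$, so the
summands with $j\le d$ form a bounded subcomplex. Replace each $S(-j)$ in this
subcomplex by $\cL^{d-j}$, and put $F_i$ in cohomological degree $-i$. The
result is an $S$-complex $\cC_d$ involving only nonnegative powers of $\cL$,
and $\cC_{-1}=0$. Again by minimality, there is an exact sequence
\begin{equation}\label{eq:ses}
0\to\cC_{d-1}\otimes\cL\to\cC_d\to\bigoplus_i\sO^{b_{id}}[i]\to0,
\end{equation}
in which the last complex has zero differential.

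For $j\ge0$, the higher cohomology of $\cL^j$ has no invariants: it vanishes
for $j>0$, and for $j=0$ this is Lemma \ref{lem:basic}(c). Taking invariants
is exact, so $H^{-i}(A,\cC_d)^G$ is the degree $d$ part of the homology
$H_i(F)$. Thus
\[
H^i(A,\cC_d)^G=0\qquad(i<0).
\]

We claim that $\cC_d$ is exact at every $x\in[0,1]\cap\Q_k$. This is trivial
for $d=-1$; assume it for $d-1$. A general $P\in\hat A$ has no cohomology, so
\eqref{eq:ses} gives $h^i_{\cC_d}(0)=h^i_{\cC_{d-1}}(\ell)$, which vanishes
for $i<0$. Corollary \ref{cor:step} now proves the claim for $d$.

The same corollary shows that $\cC_d$ is exact at $-1/s$ for some admissible
$s>1$. So is $\cC_{d-1}\otimes\cL$, by the claim for $d-1$ at $x=1-1/s$. Twist
\eqref{eq:ses} by a general bundle $\cM$ of class $-\ell/s$ on a cover. The
long exact sequence shows that $\bigoplus_i\cM^{\oplus b_{id}}[i]$ has no
cohomology in degrees $\le-2$. But $\cM^{-1}$ is ample, so $H^n(\cM)\ne0$, and
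the $i$-th summand contributes $b_{id}$ copies of this space in degree $n-i$.
Hence $b_{id}=0$ for $i\ge n+2$. As $d$ was arbitrary, $F_{n+2}=0$, and $S$ is
a polynomial ring.
\end{proof}

\end{document}
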